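\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defin}[teo]{Definition}

\title[Topological rigidity of most foliation germs]{Topological Rigidity of Most Germs of Holomorphic Foliations in Dimension at Least Three}
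\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F75; Secondary 32M25, 32S65, 60G15}
\keywords{Holomorphic vector fields, singularities, topological classification, holonomy, rigidity, minimal foliations, Gaussian analytic functions}

\begin{document}

\begin{abstract}
We give the topological classification of most singularities of holomorphic vector fields of large multiplicity on $(\C^n,0)$, $n\ge3$: up to complex conjugation it coincides with the analytic classification. The hypothesis is an open condition on the leading homogeneous part, and the proportion of leading parts of degree $\nu$ that satisfy it tends to $1$ as $\nu\to\infty$. The proof also shows that, with probability tending to $1$, a foliation by curves of degree $\nu$ on $\PP^m$, $m\geq2$, has all its leaves dense.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mar\'{\i}n, Mattei and Salem have classified generic germs of foliations on $(\C^2,0)$ up to homeomorphism, see \cite{MMS1,MMS3} and the survey \cite{MMS4}. Once the Camacho-Sad indices and the holonomy representations are fixed, the remaining topological invariants vary in a finite dimensional moduli space, which carries a complete family. This classification is much coarser than the analytic one. For instance a generic plane germ of multiplicity $\nu\ge 3$ has topologically trivial unfoldings that change the cross-ratios of its $\nu+1$ tangent lines \cite{Mattei}.

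In dimension $n\ge3$ the problem is understood for generic invertible linear parts \cite{Guck,CKP,Chaperon}, see also \cite{EL}. There too a topological class contains a continuum of analytic classes. We know of no open set of germs with zero linear part for which the classification has been obtained. The methods of dimension two rest on the topology of the complement of the separatrices, and this complement is simply connected when $n\ge3$. In this paper we solve the problem for most germs of large multiplicity, in every dimension $n\ge3$.

\medskip

By a \textbf{foliation germ} we mean the foliation by curves defined by a germ of holomorphic vector field with an isolated zero at $0\in\C^n$. The first non-zero homogeneous component of the vector field is its \textbf{leading part}. A \textbf{$\mc C^0$-conjugacy} is a germ of homeomorphism of $(\C^n,0)$ that maps leaves onto leaves; we make no assumption on orientations. We write $\overline\F$ for the image of $\F$ by complex conjugation. A germ $\F$ is \textbf{rigid} if every foliation germ that is $\mc C^0$-conjugate to $\F$ is analytically conjugate to $\F$ or to $\overline\F$.

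Let $\mc V_\nu$ be the space of homogeneous vector fields of degree $\nu$ on $\C^n$. We endow it with the unitarily invariant probability measure defined by
\begin{equation}\label{kostlan}
X=\sum_{j=0}^{n-1}\ \sum_{|I|=\nu}a_{j,I}\,\sqrt{\frac{\nu!}{I!}}\;x^I\,\partial_{x_j},
\end{equation}
where the $a_{j,I}$ are independent standard complex Gaussian variables. The probability of a complex cone is the proportion of the projective space $\PP(\mc V_\nu)$ that it occupies, for the associated Fubini-Study volume.

\begin{thmm}\label{A}
For every $n\ge3$ there are open cones $\Omega_\nu\subset\mc V_\nu$ such that
\begin{enumerate}
\item $\Prob(\Omega_\nu)\to1$ as $\nu\to\infty$,
\item every foliation germ on $(\C^n,0)$ whose leading part belongs to $\Omega_\nu$ is rigid.
\end{enumerate}
\end{thmm}

The terms of higher order are arbitrary, nothing is assumed about the second foliation, and the conjugacy need not be close to the identity or lift to a blow-up. Thus for these germs the topological moduli space is the analytic one, modulo complex conjugation. Up to this conjugation the topology determines the multiplicity, the leading part modulo linear changes and scalars, and every other analytic invariant.

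A field $X\in\mc V_\nu$ that is not a multiple of the radial field induces a foliation $\F_X$ on $\PP^m$, $m=n-1$, of degree $\nu$ in general. The measure (\ref{kostlan}) induces the Fubini-Study volume on the projective space of these foliations. Most of our work concerns the global dynamics of $\F_X$, and it gives the following result.

\begin{thmm}\label{B}
If $X\in\Omega_\nu$, then every leaf of $\F_X$ is dense in $\PP^m$, and every measurable union of leaves has zero or full Lebesgue measure. Hence, for each $m\ge2$, the proportion of foliations by curves of degree $\nu$ on $\PP^m$ that are minimal and ergodic tends to $1$ as $\nu\to\infty$.
\end{thmm}

Density of the leaves is classical for generic foliations of $\PP^2$ with an invariant line \cite[\S28]{IY}, but these form a set of measure zero. Loray and Rebelo \cite{LR} constructed a non-empty open set of minimal and ergodic foliations in each dimension and each degree $\nu\ge2$. It is obtained by perturbing special examples, and nothing is said about its size. Theorem~\ref{B} cannot be replaced by an almost sure statement in each degree, because the Jouanolou foliation of degree $2$ is structurally stable and is not minimal \cite{AD}; structural stability in every degree is announced in \cite{Geh}. We obtain no rate of convergence, and we make no claim for small $\nu$.

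\medskip

In Section~\ref{Shol} we introduce a local and open condition on the holonomy, which forces it to be non-discrete. Points whose leaf meets such a configuration are called active. The commutator argument used there comes from Ghys \cite{Ghys} and Loray-Rebelo \cite{LR}. We adapt it to pseudo-groups that preserve the exceptional divisor. Deducing transverse holomorphy from flows in the closure of a pseudo-group is an idea of Ilyashenko, Shcherbakov and Nakai, cf. \cite{IY,Nakai}.

In Section~\ref{Scrit} we show that the conclusions of both theorems hold when all the regular points of $\F_X$ are active. This requires passing from a transversely holomorphic conjugacy to a holomorphic one, which we do with an envelope of holomorphy. For germs with non-zero linear part, statements of this kind can be found in \cite{EI,Chaves}.

The central point is Theorem~\ref{prob}, proved in Section~\ref{Srandom}: with probability tending to~$1$, all regular points are active. At scale $1/\sqrt\nu$ a random field looks like a Gaussian entire vector field \cite{BSZ}. As in the barrier method of Nazarov-Sodin \cite{NS} and Gayet-Welschinger \cite{GW}, any open local configuration then occurs with positive probability. This is not enough, since an invariant set could wind between the active regions. Two further arguments exclude this. First, an invariant set that touches a large ball from outside contains an almost flat piece of leaf, which is very unlikely. So a large ball of active points can be inflated until it fills $\PP^m$. Second, one such ball is obtained by grafting a model onto the random field along a real hyperplane.

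\section{Non-discrete holonomy}\label{Shol}

Throughout the paper $n\geq3$, $m=n-1$ and $k=n-2$.

\subsection{Rich triples}
We use coordinates $(z,t)\in\C^k\times\C$ and the sup norm. We write $\Delta_r$ for the polydisc of radius $r$, $\Delta=\Delta_1$ and $E=\{t=0\}$. A holomorphic map is \textbf{adapted} if it has the form $(G(z,t),\,te^{\psi(z,t)})$, and \textbf{skew} if moreover $G$ and $\psi$ do not depend on $t$. The \textbf{diagonal part} of a vector field is the component of its Taylor series at $0$ in the span of the $z_i\partial_{z_i}$ and $t\partial_t$.

\begin{defin}\label{rich}
Let $A=\mathrm{diag}(\alpha_1,\dots,\alpha_k,\beta)$ and let $g_l=(G_l,te^{\psi_l})$, $l=1,2$, be adapted maps defined near $\overline\Delta_2$. The triple $(A,g_1,g_2)$ is \textbf{rich} if:
\begin{enumerate}[(R1)]
\item $\|A^{\pm1}-I\|<10^{-2}$, $\ |\alpha_k|^2<|\beta|<|\alpha_1|<\dots<|\alpha_k|<1$, and the numbers $1/\alpha_i$ and $\alpha_j/\alpha_i$ $(i<j)$ are non-real and have pairwise distinct moduli;
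\item $|G_l-z|<10^{-3}$ and $|\psi_l|<10^{-3}$ on $\overline\Delta_2$;
\item with $c=G_1(0)$, $L=\partial_zG_1(0)$ and $\mu=\partial_z\psi_1(0)$, no entry of $c$, $L^{-1}$ or $\mu$ vanishes;
\item the diagonal parts of $g_1^*\partial_{z_1},\ g_2^*\partial_{z_1},\dots,g_2^*\partial_{z_k}$ are linearly independent over $\C$.
\end{enumerate}
\end{defin}

\begin{lema}\label{stable}
Let $A$ satisfy (R1). Every adapted map $f$ close enough to $A$ on a given neighborhood of $\overline\Delta_2$ is diagonalized by an adapted change of coordinates $\phi$. This change depends holomorphically on $f$, is the identity when $f=A$, and is skew when $f$ is skew. Consequently every triple of adapted maps close to a rich triple becomes rich after such a change.
\end{lema}

\begin{proof}
The map $f$ has a fixed point $o\in E$ near $0$. Let $Q$ be the matrix near $I$, with diagonal entries $1$, such that $A'=Q\,Df(o)\,Q^{-1}$ is diagonal. It preserves $E$. Since $|\alpha_k|^2<|\beta|$, the sequence $A'^{-j}Q(f^j-o)$ converges near $\overline\Delta_2$, uniformly with respect to $f$. Its limit is $\phi$. The last assertion holds because (R1)--(R4) are open conditions.
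\end{proof}

A \textbf{word} is a finite composition of the maps $A^{\pm1}$ and $(g_l|_\Delta)^{\pm1}$, on its natural domain.

\begin{prop}\label{closure}
Let $(A,g_1,g_2)$ be rich. Every map $(z,t)\mapsto(Dz+b,\kappa t)$, with $D$ invertible and diagonal, $b\in\C^k$ and $\kappa\in\C^*$, is a uniform limit of words on each compact subset of $\C^{k+1}$.
\end{prop}

\begin{proof}
Let $\g$ be the set of holomorphic vector fields $Z$ on $\Delta$, tangent to $E$, such that for each $s\in\R$ the map $\exp(sZ)$ is a uniform limit of words on every compact subset of its domain. Suppose that $\varphi_j$ are words, or limits of words, that $\eta_j\to0^+$, and that $(\varphi_j-\id)/\eta_j\to Z$ locally uniformly on $\Delta$. By the convergence of Euler's scheme, $\varphi_j^{\pm\lfloor s/\eta_j\rfloor}\to\exp(\pm sZ)$, so that $Z\in\g$. It follows that $\g$ is a real vector space, closed for locally uniform convergence.

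Let $e$ be the least integer with $|\alpha_k|^e\le1/2$. By (R1) we have $A^e\Delta\subset\Delta_{1/2}$ and $\|A^{-e}\|\le5$. The space $\g$ is stable under $A^*$ and under $(g_l\circ A^e)^*$.

The monomial vector fields tangent to $E$ are eigenvectors of $A^*$. The \textbf{expanding} ones are $\partial_{z_i}$ and $z_j\partial_{z_i}$, $i<j$, with eigenvalues $1/\alpha_i$ and $\alpha_j/\alpha_i$. The diagonal ones have eigenvalue $1$, and all the others are contracted. Write accordingly $Z=Z^+ +Z^0+Z^-$. By (R1) and the Schwarz lemma there are $C$ and $\vartheta<1$ such that
\begin{equation}\label{contr}
\|(A^*)^lZ^-\|_\Delta\le C\vartheta^l\|Z\|_\Delta,\qquad l\ge0 .
\end{equation}

\textit{Step 1. If $Z\in\g$, then $Z^0\in\g$, and $\C M\subset\g$ for each expanding monomial $M$ that occurs in $Z$.} Replacing $Z$ by $A^*Z$, we may assume that $Z$ is bounded. Take a real polynomial $q$ that vanishes at the expanding eigenvalues, with $q(1)=1$. Then $(A^*)^lq(A^*)Z\to Z^0$. Now let $\kappa$ be the eigenvalue of $M$. By (R1) there is a real polynomial $q$ that vanishes at $1$ and at the other expanding eigenvalues, but not at $\kappa$. A subsequence of $|\kappa|^{-l}(A^*)^lq(A^*)Z$ converges to $aM$ with $a\ne0$. Thus $aM$ and $\kappa aM$ lie in $\g$, and $\kappa\notin\R$.

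\textit{Step 2. Some element of $\g$ contains an expanding monomial.} For a word $g=\id+v$ on $\Delta$ with $\eta=\|v\|_\Delta\le10^{-2}$, set
\[
\mc T(g)=A^{-e}\circ g^{-1}\circ A^{-1}\circ g\circ A^{e+1}.
\]
On $\Delta_{3/4}$ we have $\|Dv\|\le4\eta$. So $g$ is injective there, its image contains $\Delta_{2/3}$, and its inverse is $2$-Lipschitz. For $x\in\Delta_{1/2}$ we have $|A^{-1}v(Ax)-v(x)|\le3\eta/100$. Hence $\mc T(g)$ is defined on $\Delta$ and
\[
\|\mc T(g)-\id\|_\Delta\le5\cdot2\cdot3\eta/100\le\eta/2 .
\]
Moreover $\mc T(g)(0)=0$ would imply $A^{-1}g(0)=g(0)$, that is $g(0)=0$. Since $g_1(0)\neq0$, the words $\mc T^j(g_1)=\id+v_j$ satisfy $\|v_j\|_\Delta\to0$ and $v_j(0)\ne0$.

Because $v_j(0)\ne0$, the norm of $(A^*)^lv_j^+$ tends to infinity with $l$. Let $l_j$ be the first $l\ge0$ for which it is at least $\|v_j\|_\Delta^{1/2}$, and let $\eta_j$ be its value. Then $\eta_j\to0$. By (\ref{contr}),
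\[
A^{-l_j}\circ\mc T^j(g_1)\circ A^{l_j}=\id+(A^*)^{l_j}v_j^+ +O(\|v_j\|_\Delta),\qquad \|v_j\|_\Delta=o(\eta_j).
\]
A subsequence of $(A^*)^{l_j}v_j^+/\eta_j$ converges to a non-zero combination of expanding monomials, and this limit belongs to $\g$.

\textit{Step 3.} By the previous steps, $\g$ contains an expanding monomial $M=\partial_{z_i}$ or $M=z_j\partial_{z_i}$. The value of $g_1^*M$ at $0$ is the $i$-th column of $L^{-1}$, multiplied by $1$ or by $c_j$. By (R3) and Step~1, $\g$ contains all the lines $\C\partial_{z_i}$. By (R4) and Step~1 it contains all the diagonal fields.

The complex span $\mathfrak a$ of these fields is the Lie algebra of the group in the statement, and it is normalized by $A$. Let $Z\in\mathfrak a$ and let $S$ be compact. For large $j$, the map $A^j$ sends $\exp(sZ)(S)$, $0\le s\le1$, into $\Delta$. The identity $\exp Z=A^{-j}\circ\exp(A^j_*Z)\circ A^j$ ends the proof.
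\end{proof}

\begin{cor}\label{J}
Let $(A,g_1,g_2)$ be rich. Suppose that $\Delta_2\setminus E$ carries a second structure $J'$ of complex manifold, with the same topology, for which $A$ and the restrictions of $g_1,g_2$ to $\Delta\setminus E$ are holomorphic. Then $J'$ is the standard structure $J$ or its conjugate $-J$.
\end{cor}

\begin{proof}
Extend $J'$ to an $A$-invariant structure on $\C^k\times\C^*$. Words are $J'$-holomorphic, hence so are the maps of Proposition~\ref{closure}. A continuous action of a Lie group by diffeomorphisms is smooth \cite[Chapter~V]{MZ}. Apply this to the simply transitive action of the group $\C^k\times\C^*$. Its orbit map is bijective and of constant rank, so $J$ and $J'$ define the same smooth structure.

Thus $J'$ is a tensor, and it is constant in the frame $(\partial_{z_1},\dots,\partial_{z_k},t\partial_t)$. It commutes with all the matrices $\mathrm{diag}(D,1)$. Therefore it acts as $\epsilon_iJ$ on $\C\partial_{z_i}$, with $\epsilon_i=\pm1$, and as some complex structure $J_0$ on $\C t\partial_t$. It also commutes with the matrix of $Dg_1(0,t)$ in this frame, which tends to $\left(\begin{smallmatrix}L&0\\ \mu&1\end{smallmatrix}\right)$ as $t\to0$. Since $\mu_i\ne0$, we get $J_0=\epsilon_iJ$ for every $i$.
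\end{proof}

\subsection{Active points}\label{Sactive}
Let $D\subset\C^m$ be open and let $\xi=(V,V_0)$ be a pair formed by a holomorphic vector field $V$ and a holomorphic function $V_0$ on $D$. Points where $V\neq0$ are \textbf{regular}, and leaves consist of regular points. Let $T$ be a $k$-dimensional transversal to $V$. A continuous family of paths in the leaves, from $T$ to $T$, defines a holonomy map $G$ and a function $\psi=\int V_0\,d\tau$, where $\tau$ is the time of $V$. The skew map $(G,te^\psi)$ is a holonomy map of the field $V+V_0\,t\partial_t$. We call it a \textbf{holonomy map of $\xi$}. If $t$ is replaced by $te^{\chi}$, with $\chi\in\mc O(T)$, then $\psi$ is replaced by $\psi+\chi\circ G-\chi$.

\begin{defin}
The transversal $T$ is \textbf{rich} if, for some coordinates $z$ on $T$ and some $\chi$, three holonomy maps of $\xi$ form a rich triple, the functions $\psi_l$ of Definition~\ref{rich} being those just defined. A regular point is \textbf{active} if its leaf meets the part $\{|z|<1\}$ of a rich transversal.
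\end{defin}

This notion does not change when $\xi$ is multiplied by a function without zeros. By Lemma~\ref{stable}, the set of pairs $(\xi,x)$ with $x$ active is open in $\mc O(D)^{m+1}\times D$, for locally uniform convergence.

Note also that for a rich transversal, a word defined on a polydisc slightly larger than $\Delta_2$, with values in that polydisc, is a holonomy map. Indeed, if a power of $A$ joins two points of a polydisc, the intermediate points lie in the same polydisc.

We now construct a model. We write the points of $\C^m$ as $w=(w_1,z)$, and we set $H=\{\re w_1>0\}$ and $P(w_1)=(w_1-1)(w_1-2)(w_1-3)$.

\begin{lema}\label{model}
There is a family of polynomial pairs $Y^\varepsilon$, affine in $\varepsilon$, whose component along $\partial_{w_1}$ is $P(w_1)$, with the following property. If $S\subset\{0<\re w_1<1\}$ is compact and $\varepsilon>0$ is small enough, then every point of $S$ is active for the restriction of $Y^\varepsilon$ to $H$.
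\end{lema}

\begin{proof}
Choose $A$ satisfying (R1). For instance take $\beta=e^{-\delta(1+i)a_0}$ and $\alpha_j=e^{-\delta(1+i)a_j}$, with generic $2>a_0>\dots>a_k>1$ and small $\delta>0$. Let $Z_0$ be a diagonal linear field with $\exp(2\pi iZ_0)=A$. With $\sigma=z_1+\dots+z_k$, put
\[
Z_1=(1+\sigma)\sum_i\partial_{z_i}+\sigma\,t\partial_t,\qquad Z_2=\sum_iz_i^2\partial_{z_i}.
\]
We take for $Y^\varepsilon$ the pair corresponding to the field
\[
P(w_1)\Big(\partial_{w_1}+\frac{Z_0}{w_1-1}+\frac{\varepsilon Z_1}{w_1-2}+\frac{\varepsilon Z_2}{w_1-3}\Big).
\]
Let $T=\{w_1=2+i\}$ and let $f,g_1,g_2$ be the holonomy maps along simple loops in $\{\re w_1>0\}$ around $1,2,3$. Then $f=A+O(\varepsilon)$. The variational equation and the residue theorem give
\[
g_l=\id+2\pi i\,\varepsilon\,D_l^*Z_l+O(\varepsilon^2),\qquad l=1,2,
\]
where the invertible diagonal matrix $D_l$ is the transport from $2+i$ to $l+1$ for $\varepsilon=0$. The change of coordinates that diagonalizes $f$ is $\id+O(\varepsilon)$, so it does not alter these expansions.

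The field $D_l^*Z_l$ contains the same monomials as $Z_l$. This gives (R3) for small $\varepsilon\neq0$. Up to $O(\varepsilon^2)$, the diagonal parts of $g_1^*\partial_{z_1}$ and $g_2^*\partial_{z_i}$ are fixed non-zero multiples of $\varepsilon\,t\partial_t$ and $\varepsilon z_i\partial_{z_i}$. This gives (R4). Hence $T$ is rich for small $\varepsilon\ne0$.

Finally, for $\varepsilon=0$ each point of $S$ is joined in $H$ to $T\cap\{|z|<1/2\}$ by a path in its leaf that turns many times around $w_1=1$. By compactness this persists for small $\varepsilon$.
\end{proof}

\subsection{Invariant sets}
An \textbf{invariant set} will always mean the closure of a union of leaves. Since the active points form an open union of leaves, the closure $K(\xi)$ of the set of regular points that are not active is an invariant set, and it contains no active point.

\begin{lema}\label{max}
Let $K$ be an invariant set of a vector field $V$ defined near a closed ball $\overline B\subset\C^m$, and let $p\in K\cap B$. For every linear form $\lambda$ there is $x\in K\cap\partial B$ with $\re\lambda(x)\le\re\lambda(p)$. In particular $K$ meets $\partial B$.
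\end{lema}

\begin{proof}
For $\eta>0$, the function $-\re\lambda+\eta(|w|^2+\log|V|)$ is upper semicontinuous, equal to $-\infty$ at the zeros of $V$, and strictly subharmonic on the leaves. So its maximum on $K\cap\overline B$ is attained on $\partial B$. Letting $\eta\to0$ gives the result when $p$ is regular, and regular points are dense in $K$.
\end{proof}

\section{A criterion for rigidity}\label{Scrit}

\subsection{Transversely holomorphic conjugacies}
In flow boxes, a $\mc C^0$-conjugacy $h$ sends plaques into plaques and induces local homeomorphisms between transversals. We say that $h$ is \textbf{transversely holomorphic}, resp. \textbf{antiholomorphic}, on an open set if these induced maps are so.

\begin{teo}\label{stein}
Let $n\ge3$. If two foliation germs on $(\C^n,0)$ are conjugate by a homeomorphism that is transversely holomorphic outside $0$, then they are analytically conjugate.
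\end{teo}

\begin{proof}
Let $Z$ and $Z'$ be vector fields that define the foliations on balls $B$ and $B'$ and vanish only at $0$. We assume $h(B)\subset B'$ and write $B^*=B\setminus\{0\}$.

\textit{Step 1.} Cover $B^*$ by small open sets $U_i$ such that $h(U_i)$ lies in a flow box with coordinates $(\tau_i,\zeta_i)\in\C\times\C^{n-1}$ in which $Z'=\partial_{\tau_i}$. By hypothesis $\zeta_i\circ h$ is a holomorphic submersion, constant along $Z$. Locally $\tau_j-\tau_i$ is a holomorphic function of $\zeta_i$. Therefore the functions $(\tau_j-\tau_i)\circ h$ are holomorphic first integrals of $Z$, and they form a cocycle. Since $n\ge3$ we have $H^1(B^*,\mc O)=0$ \cite{Scheja}. So there are $a_i\in\mc O(U_i)$ such that the functions $\tau_i\circ h-a_i$ glue to a continuous function $\theta$ on $B^*$. The functions $Z(a_i)$ also glue, and by Hartogs' theorem they define $\rho\in\mc O(B)$.

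On a thin connected neighborhood $W\subset B^*\times\C$ of the graph of $\theta$, set
\[
F(x,\tau)=\exp\big((\tau-\theta(x))Z'\big)(h(x))\in B'.
\]
In the flow boxes $F=(\tau+a_i(x),\,\zeta_i\circ h(x))$. Hence $F$ is a holomorphic submersion, and its fibers are tangent to $Z-\rho\,\partial_\tau$. More precisely
\begin{equation}\label{ident}
D_xF\cdot Z=\rho\;Z'\circ F,\qquad dF_1\wedge\dots\wedge dF_n=u\;\iota_{Z-\rho\partial_\tau}(dx_1\wedge\dots\wedge dx_n\wedge d\tau),
\end{equation}
where $u\in\mc O(W)$ has no zero.

\textit{Step 2.} Let $\widetilde W$ be the envelope of holomorphy of $W$. It is a Stein manifold spread over $\C^{n+1}$ by $(x,\tau)$, and holomorphic functions on $W$ extend to it without taking new values \cite[\S5.4]{Hor}. So $u$ has no zero on $\widetilde W$. By convexity, $x$ and $F$ still take their values in $B$ and $B'$, and (\ref{ident}) holds on $\widetilde W$.

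By the theorem of Andreotti and Frankel \cite{AF}, a Stein manifold has no homology in degrees above its complex dimension. Since $2n-1>n+1$, the graph of $\theta$ over a sphere centered at $0$ bounds in $\widetilde W$. This sphere does not bound in $B^*$. Hence there is $\tilde w\in\widetilde W$ with $x(\tilde w)=0$.

\textit{Step 3.} By (\ref{ident}), the critical set of $F$ is the zero set of $Z-\rho\partial_\tau$. It is contained in $\{x=0\}$, which has codimension $n\ge3$. But the set where a holomorphic $n\times(n+1)$ matrix has rank less than $n$ has codimension at most $2$ at each of its points. So $F$ has no critical point. Therefore $\rho(0)\ne0$ and $\ker DF(\tilde w)=\C\partial_\tau$. Near $\tilde w$, the map $\phi=F(\cdot,\tau(\tilde w))$ is a local biholomorphism with $D\phi\cdot Z=\rho\,Z'\circ\phi$. This forces $Z'(\phi(0))=0$, hence $\phi(0)=0$.
\end{proof}

\subsection{The open sets $\Omega_\nu$}
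Let $X\in\mc V_\nu$, $\nu\geq2$, and put $N=\lfloor\sqrt\nu\rfloor$. A \textbf{chart centered at} $q\in\PP^m$ is obtained by choosing unitary coordinates $(x_0,\dots,x_m)$ with $q=[1:0:\dots:0]$ and setting $x=t\,(1,w/N)$. Then $(w,t)$ are coordinates on the blow-up of the origin, and the exceptional divisor is $E=\{t=0\}\simeq\PP^m$. The strict transform of $X$ is generated by
\begin{equation}\label{chart}
V+\tfrac1N\,V_0\,t\partial_t,\qquad V_0=X_0(1,w/N),\qquad V_j=X_j(1,w/N)-\tfrac1N\,w_jV_0 .
\end{equation}
We call $\xi=(V,V_0)$ the \textbf{pair of the chart}. The field $V$ defines $\F_X$, and its zeros are the singular points. A regular point of $\F_X$ is \textbf{active} if its leaf contains a point that is active for the pair of some chart.

At a singular point, the linear part of (\ref{chart}) has an eigenvalue $\lambda_0$ normal to $E$ and eigenvalues $\lambda_1,\dots,\lambda_m$ tangent to $E$. They do not change when terms of higher order are added to $X$. We consider the condition
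\begin{enumerate}
\item[(H)] \textit{at each singular point, $\lambda_0\neq0$ and $\lambda_j/\lambda_0\notin\R$ for $j=1,\dots,m$.}
\end{enumerate}
It is open, and it holds almost surely. Indeed the $\lambda_j$, $j\geq1$, are non-zero on a Zariski open set, which contains $\sum x_j^\nu\partial_{x_j}$. Adding to $X$ the product of the radial field by a form $R$ of degree $\nu-1$ leaves $\F_X$ and these $\lambda_j$ unchanged, and it translates $\lambda_0$ by a multiple of the value of $R$ at the singular point. We conclude by Fubini's theorem.

\begin{defin}
$\Omega_\nu$ is the set of the fields $X\in\mc V_\nu$ that satisfy (H) and for which all the regular points of $\F_X$ are active.
\end{defin}

The cone $\Omega_\nu$ is open. Indeed, under a small perturbation all the points outside fixed small balls around the singular points remain active, by compactness. By Lemma~\ref{max} the same is then true of the regular points inside these balls.

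\begin{teo}\label{criterion}
Every foliation germ with leading part in $\Omega_\nu$ is rigid.
\end{teo}

\begin{proof}
Let $\F$ have leading part $X\in\Omega_\nu$, and let $h$ be a $\mc C^0$-conjugacy from $\F$ to a germ $\G$, defined on a ball $B$. Let $\mc R^+$ and $\mc R^-$ be the largest open subsets of $B\setminus\{0\}$ on which $h$ is transversely holomorphic, resp. antiholomorphic. They are disjoint. They are unions of leaves, because the holonomy maps of both foliations are holomorphic. We put $\mc R=\mc R^+\cup\mc R^-$ and we work in the blow-up.

\textit{Step 1. Each regular point of $E$ has a neighborhood $O$ with $O\setminus E\subset\mc R$.} Since the point is active and $\mc R$ is a union of leaves, it suffices to treat the points of the part $\{|z|<1\}$ of a rich transversal $T$. Let $(A,g_1,g_2)$ be its triple. By (\ref{chart}), the holonomy maps of the strict transform of $X$ are obtained from those of $\xi$ by dividing $\psi$ and $\chi$ by $N$. Let $\tilde g_l=(G_l,te^{\psi_l/N})$. The triple $(A,\tilde g_1,\tilde g_2)$ is still rich: $\mu$ and the coefficients of $t\partial_t$ in (R4) are simply divided by $N$.

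We claim that $A$ is a limit of holonomy maps of the strict transform of $X$, uniformly near $\overline\Delta_2$. By Proposition~\ref{closure}, $\xi$ has holonomy maps $(G^{(j)},te^{\psi^{(j)}})$ such that
\[
G^{(j)}\to(\alpha_1^{1/N}z_1,\dots,\alpha_k^{1/N}z_k),\qquad e^{\psi^{(j)}}\to\beta .
\]
Along a subsequence, $e^{\psi^{(j)}/N}$ converges to an $N$-th root of $\beta$. So the $N$-th iterates of the maps $(G^{(j)},te^{\psi^{(j)}/N})$ converge to $A$, which proves the claim.

Fix such a holonomy map $f$ very close to $A$. The maps $f,\tilde g_1,\tilde g_2$ are defined by three compact families of paths. Now apply a homothety of large ratio to $\F$. After multiplication by a constant, its vector field becomes arbitrarily close to $X$ on a given compact set, and $B$ becomes arbitrarily large. Thus $\F$ has three adapted holonomy maps on $T\times\C$ that are close to $(A,\tilde g_1,\tilde g_2)$ and are defined by paths in $B$. By Lemma~\ref{stable} they form a rich triple in suitable coordinates.

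Pulling back by $h$ the transverse structure of $\G$ gives a second complex structure on $\Delta_2\setminus E$, for which these three maps are holomorphic. Corollary~\ref{J} gives $\Delta_2\setminus E\subset\mc R$.

\textit{Step 2. Singular points.} Let $Z$ generate the strict transform of $\F$ near a singular point, in coordinates $(w,t)$ centered at this point, with $\lambda_0=1$. By (H), for small $\eta>0$ the numbers $\theta_\pm=-\eta\pm i$ are such that $\re(\theta_+\lambda_j)$ and $\re(\theta_-\lambda_j)$ are non-zero and of opposite signs, for all $j\ge1$. So the real flows of $\theta_+Z$ and $\theta_-Z$ have a hyperbolic zero. Their local stable manifolds are complex and transverse, and they meet along a smooth curve $\Gamma$ tangent to the eigenline of $\lambda_0$.

Take a small box $Q=\{|w|\le r,\ |t|\le\delta\}$. Since $Z(t)/t$ is close to $1$, both flows decrease $|t|$ in $Q$. A point of $Q\setminus(E\cup\Gamma)$ leaves $Q$ under at least one of them, and it does so through $\{|w|=r,\ 0<|t|\le\delta\}$. By Step~1 this set lies in $\mc R$ if $\delta$ is small. Hence $Q\setminus(E\cup\Gamma)\subset\mc R$.

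\textit{Step 3.} By compactness of $E$, the set $\mc R$ contains a punctured ball minus finitely many analytic curves. This set is connected, so it lies in $\mc R^+$ or in $\mc R^-$. Its complement meets a generic small transversal through any given point in a discrete set, which is removable for continuous holomorphic or antiholomorphic maps. So $h$ is transversely holomorphic on a punctured ball, or transversely antiholomorphic. Theorem~\ref{stein} applies to $\F$ and $\G$ in the first case, and to $\overline\F$ and $\G$ in the second.
\end{proof}

\begin{prop}\label{minimal}
If $X\in\Omega_\nu$, then $\F_X$ is minimal and ergodic.
\end{prop}

\begin{proof}
On the part $\{|z|<1\}$ of a rich transversal, small translations are limits of holonomy maps, in the $\mc C^1$ topology. So the closure of a leaf either contains this part or misses it. Likewise a measurable union of leaves has zero or full measure in it. Since all regular points are active, the same alternatives hold near every regular point, and the set of regular points is connected.
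\end{proof}

\section{Invariant sets of random foliations}\label{Srandom}

Theorems~\ref{A} and~\ref{B} follow from Theorem~\ref{criterion}, Proposition~\ref{minimal} and the next result.

\begin{teo}\label{prob}
$\Prob(\Omega_\nu)\to1$ as $\nu\to\infty$.
\end{teo}

In this section $B_r$ is the Euclidean ball of radius $r$ centered at $0\in\C^m$. Upper bounds for probabilities are understood for the outer measure.

\subsection{The scaling limit}
Let $\xi=(V,V_0)$ be the random pair on $\C^m$ whose $m+1$ components are independent copies of the Gaussian entire function $\sum_Ia_Iw^I/\sqrt{I!}$, with covariance $e^{\langle w,w'\rangle}$. We call it the \textbf{limit pair}. We shall use three standard facts.

\begin{enumerate}[(G1)]
\item For $q\in\C^m$, the pair $\xi^q(w)=e^{-\langle w,q\rangle-|q|^2/2}\,\xi(w+q)$ has the same law as $\xi$. This is checked on the covariance.
\item If $Y$ is a polynomial pair and $r\in\R$, the laws of $\xi$ and $\xi+e^{rw_1}Y$ have the same null sets. This is the Cameron-Martin theorem \cite[Theorem~2.4.5]{Bog}, since $e^{rw_1}Y$ is square integrable for the weight $e^{-|w|^2}$.
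\item For a random $X\in\mc V_\nu$, the law of the pair of a chart does not depend on the chart. The pairs of charts centered at finitely many fixed distinct points converge in law, in $\mc O(\C^m)^{m+1}$, to independent copies of $\xi$.
\end{enumerate}
For (G3), observe that each $X_j(1,w/N)$ has covariance $(1+\langle w,w'\rangle/N^2)^\nu$, which tends to $e^{\langle w,w'\rangle}$. The covariances between charts centered at distinct points tend to $0$ exponentially, on compact sets. Tightness follows from the local bounds on the variances. Finally, almost surely $V$ has no zero on a given sphere, since the sphere has real dimension less than $2m$.

\subsection{Contacts with large balls}
A vector field on $B_5$ has an \textbf{$s$-contact} if there are an invariant set $K\subset B_5$, a point $p\in K\cap B_1$ and a linear form $\lambda$ of norm $1$ such that
\begin{equation}\label{contact}
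\re\lambda(w-p)\ge-1/s\qquad\text{for all }w\in K\cap B_3 .
\end{equation}
An $s$-contact is an $s'$-contact for every $s'\le s$. We say that a ball \textbf{touches} $K$ at $p$ if its interior misses $K$ and $p\in K$ lies on its boundary. If a ball of center $c$ and radius $\rho$ touches $K$ at $p\in B_1$, then $|w-p|^2+2\re\langle w-p,p-c\rangle\ge0$ on $K$, and there is a $(\rho/8)$-contact.

\begin{prop}\label{nocontact}
There are constants $C$ and $\nu_0$ such that, for all $s>0$,
\[
\Prob(V\text{ has an $s$-contact})\le C\,s^{-2m-1}
\]
in each of the following cases: $V$ is the vector field of a chart and $\nu\ge\nu_0$; or $V$ is the sum of the limit vector field and of a deterministic holomorphic field bounded by $1$ on $B_5$.
\end{prop}

\begin{proof}
We only use the following properties, for finitely many values of the integers $a$ and $J$, with constants that do not depend on the case.
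\begin{enumerate}[(i)]
\item $\mathbb E\sup_{B_4}|V|^a\le C_a$.
\item The $J$-jet of $V$ at a point of $\overline B_2$ has a density bounded by $C_J$.
\item If $x_1,\dots,x_J\in\overline B_2$ are at mutual distances at least $1/J$, then $(V(x_1),\dots,V(x_J))$ has a density bounded by $C_J$.
\end{enumerate}
Property (i) follows from the sub-mean value inequality and the bound on the variance. For the limit field, the Gaussian vectors in (ii) and (iii) are non-degenerate, because polynomials can take arbitrary jets and values. The bounds are then uniform by compactness. They are not affected by a translation, and they hold for large $\nu$ because the covariances converge.

We may assume that $s$ is large. Put $M=2m+1$, $\Lambda=s^\epsilon$ and $\delta=\Lambda^{-2m}$, where $\epsilon>0$ will be chosen in Step~2 in terms of $m$ only. By (i), up to an event of probability $O(s^{-M})$, we have $|V|\le\Lambda$ on $B_4$. We assume this bound from now on.

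\textit{Step 1. A sphere on which $V$ is not small.} Let $J_1\ge M/\epsilon$ and consider the spheres of radii $1+i/J_1$, $i=1,\dots,J_1$. On each of them take a net of mesh $\delta/\Lambda$, with $O((\Lambda/\delta)^{2m-1})$ points. If $\min|V|<\delta$ on all these spheres, then by Cauchy's estimates each net contains a point where $|V|\le C\delta$. By (iii) this has probability at most
\[
C(\Lambda/\delta)^{(2m-1)J_1}\,\delta^{2mJ_1}=C\Lambda^{-J_1}\le Cs^{-M}.
\]
So we may assume that $|V|\ge\delta$ on one of these spheres, say $S$.

\textit{Step 2. An almost flat piece of leaf.} Suppose that (\ref{contact}) holds. By Lemma~\ref{max} there is $x\in K\cap S$ with $\re\lambda(x-p)\le0$. For $|\tau|<1/\Lambda$ the point $\exp(\tau V)(x)$ stays in $K\cap B_3$. Hence the holomorphic function
\[
\varphi(\tau)=\lambda\big(\exp(\tau V)(x)-x\big)
\]
satisfies $\varphi(0)=0$ and $\re\varphi\ge-1/s$. Its $j$-th derivative at $0$ is $(V^j\lambda)(x)$, where $V$ acts as a derivation. Carath\'eodory's inequality gives
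\[
|(V^j\lambda)(x)|\le2\,j!\,\Lambda^j/s,\qquad j\ge1 .
\]

Let $J=2m+M$. Take a net of mesh $1/s$, with $O(s^{4m})$ points, in the set of the pairs $(x,\lambda)$ with $x\in\overline B_2$ and $|\lambda|=1$. The function $(V^j\lambda)(x)$ is $C\Lambda^j$-Lipschitz in $(x,\lambda)$. So, if $\epsilon$ is small, some pair of the net satisfies
\begin{equation}\label{flex}
|V(x)|\ge\delta/2,\qquad|(V^j\lambda)(x)|\le\eta:=C\Lambda^{J+1}/s\quad\text{for }2\le j\le J+1 .
\end{equation}
Fix a pair of the net and write $v=V(x)$. Then
\[
(V^j\lambda)(x)=\lambda\big(D^{j-1}V(x)(v,\dots,v)\big)+\text{a polynomial in the $(j-2)$-jet of $V$ at $x$}.
\]
When this $(j-2)$-jet is fixed and $|v|\geq\delta/2$, the right-hand side is an affine function of $D^{j-1}V(x)$ whose linear part has norm at least $c\,\delta^J$. The $J$-jet of $V$ at $x$ is bounded by $C\Lambda$. Let $d$ be the complex dimension of the space of $J$-jets. By Fubini's theorem and (ii), the probability of (\ref{flex}) is at most $C\Lambda^{2d}(\eta\,\delta^{-J})^{2J}$. Summing over the net we obtain
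\[
C\,s^{4m-2J}\Lambda^{b}=C\,s^{-2M+b\epsilon},
\]
where $b$ depends only on $m$. It suffices to choose $\epsilon\le M/b$.
\end{proof}

Fix a lattice $\mc L\subset\C^m$ such that every point is at distance less than $1$ from $\mc L$. If a ball of radius $\rho$ touches an invariant set of $V$ at a point $p$, then the vector field of $\xi^q$ has a $(\rho/8)$-contact for some $q\in\mc L$ with $|q-p|<1$. We shall combine this with the estimate
\begin{equation}\label{sum}
\sum_{q\in\mc L,\ |q|\ge\rho}|q|^{-2m-1}\le C/\rho .
\end{equation}

\begin{cor}\label{half}
Almost surely, every leaf of the limit vector field meets the half-space $H$.
\end{cor}

\begin{proof}
By (G1), Proposition~\ref{nocontact} and (\ref{sum}), the probability that some ball centered at $0$, of radius at least $\rho\geq2$, touches an invariant set is $O(1/\rho)$. By (G1) the same holds for any other center. If a leaf misses $H$, then its closure is at distance at least $\rho$ from the point $(\rho,0,\dots,0)$, for every $\rho$.
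\end{proof}

\subsection{Grafting the model}
For a pair $\xi$ on $\C^m$ and the model $Y^\varepsilon$ of Lemma~\ref{model}, we set
\[
\xi_{\varepsilon,r}=\xi+e^{rw_1}Y^\varepsilon .
\]
As $r\to+\infty$, we have $\xi_{\varepsilon,r}\to\xi$ on $\{\re w_1<0\}$ and $e^{-rw_1}\xi_{\varepsilon,r}\to Y^\varepsilon$ on $H$, locally uniformly. The next lemma shows that leaves cross the wall between these two regimes.

\begin{lema}\label{graft}
Let $\xi=(V,V_0)$ be an entire pair. Let $S\subset\{\re w_1<0\}$ be a compact set of regular points whose leaves all meet $H$. For every small $\varepsilon>0$ there is $r_0$ such that, for $r\ge r_0$, all the points of $S$ are regular and active for $\xi_{\varepsilon,r}$.
\end{lema}

\begin{proof}
By compactness it suffices to prove this on a neighborhood, independent of $\varepsilon$, of a given point $x\in S$. The function $w_1$ is not constant on the leaf of $x$, so the zeros of $V_1$ are discrete in this leaf. Join $x$ to $H$ by a path in the leaf that avoids them, except perhaps at $x$. Let $y$ be the first point of this path with $\re y_1=0$. Then $V_1(y)\ne0$ and $P(y_1)\ne0$.

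Choose a ball $Q$ centered at $y$ on which $|P|$ and $|V_1/P|$ are bounded below, and on which the argument of $V_1/P$ varies by less than $\pi/4$. For each $r$, choose $b_r\in\R$ with $|b_r-\im y_1|\le\pi/r$ such that $e^{irb_r}$ has the same argument as $V_1(y)/P(y_1)$. At the points of $Q$ where $w_1=a+ib_r$, $a\in\R$, the first component of $\xi_{\varepsilon,r}$ satisfies
\[
|V_1+e^{rw_1}P|\ge c\,(1+e^{ra}),
\]
while the other components are bounded by $C(1+e^{ra})$. The constants do not depend on $r$ or on $\varepsilon\in[0,1]$. So, over the line $\im w_1=b_r$, the leaves of $\xi_{\varepsilon,r}$ in $Q$ are graphs of slope at most $C/c$.

Fix a small $\eta>0$. The plaque of $V$ through $y$ is a graph over $w_1$. Let $y^-$ be its point with $w_1=y_1-\eta$. It is at distance $O(\eta)$ from $y$, and it is joined to $x$ by a path in the leaf contained in $\{\re w_1<0\}$. Hence there is a neighborhood $O$ of $x$ such that, for large $r$, the $\xi_{\varepsilon,r}$-leaf of each point of $O$ contains a point at distance $O(\eta)$ from $y$ with $w_1=-\eta+ib_r$. By the bound on the slope, this leaf stays in $Q$ over the segment $[-\eta,\eta]+ib_r$. So it meets the compact set
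\[
S'=\overline Q\cap\{\re w_1=\eta\}.
\]
For small $\varepsilon$, the points of $S'$ are active for $Y^\varepsilon|_H$, by Lemma~\ref{model}. Since this is an open condition, they are active for $\xi_{\varepsilon,r}$ when $r$ is large.
\end{proof}

Let $\mc A_R$ be the set of entire pairs for which all the points of $\partial B_R$ are regular and active. It is open. By Lemma~\ref{max}, if $\xi\in\mc A_R$ then $K(\xi)$ misses $\overline B_R$.

\begin{prop}\label{positive}
There is $p_0>0$ such that the limit pair satisfies $\Prob(\xi\in\mc A_R)\ge p_0$ for all large integers $R$.
\end{prop}

The point is that $p_0$ does not depend on $R$.

\begin{proof}
Let $\mathbb B_\rho$ be the ball of radius $\rho$ centered at $(-2\rho,0,\dots,0)$. Suppose that $\mathbb B_\rho$, with $\rho\ge\rho_0\ge7$, touches an invariant set of $\xi_{\varepsilon,r}$. Then the vector field of $(\xi_{\varepsilon,r})^q$ has a $(|q|/32)$-contact for some $q\in\mc L$ with $|q|\ge\rho_0-1$ and $\re q_1\le-6$. For such $q$ and for $w\in B_5$,
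\[
\big|(e^{rw_1}Y^\varepsilon)^q(w)\big|\le e^{-r}\,e^{5|q|-|q|^2/2}\,|Y^\varepsilon(w+q)| .
\]
When $r$ is large this is at most $1$, uniformly in $q$ and $\varepsilon\in[0,1]$. By Proposition~\ref{nocontact} and (\ref{sum}) we can therefore fix $\rho_0$ such that, for all $\varepsilon\in[0,1]$ and all large $r$,
\begin{equation}\label{slide}
\Prob\big(\text{some $\mathbb B_\rho$, $\rho\ge\rho_0$, touches an invariant set of $\xi_{\varepsilon,r}$}\big)\le1/4 .
\end{equation}

By Corollary~\ref{half}, Lemma~\ref{graft} applies almost surely to $S=\partial\mathbb B_{\rho_0}$. Using Fatou's lemma twice, we can fix $\varepsilon$, and then a large $r$, such that with probability at least $3/4$ all the points of $\partial\mathbb B_{\rho_0}$ are regular and active for $\xi_{\varepsilon,r}$. On this event $K(\xi_{\varepsilon,r})$ misses $\overline{\mathbb B}_{\rho_0}$. If it met $\overline{\mathbb B}_\rho$ for some $\rho>\rho_0$, the first such ball would touch it. So by (\ref{slide}), with probability at least $1/2$, it misses all these balls.

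Let $\mc A'$ be the Borel set of the pairs for which, for every integer $R\ge\rho_0$, all the points of $\partial\mathbb B_R$ are regular and active. Almost surely these spheres contain no zero, so $\Prob(\xi_{\varepsilon,r}\in\mc A')\ge1/2$. By (G2), $p_0:=\Prob(\xi\in\mc A')$ is positive. By (G1), $\Prob(\xi\in\mc A_R)\ge p_0$ for every integer $R\ge\rho_0$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{prob}]
Let $K_X\subset\PP^m$ be the closure of the set of regular points of $\F_X$ that are not active. Since (H) holds almost surely, we must show that $\Prob(K_X=\emptyset)\to1$. We denote by $d$ the Fubini-Study distance, of diameter $\pi/2$.

\textit{Step 1. Inflating a ball.} We claim that for $q_0\in\PP^m$, $R\geq2$ and large $\nu$,
\begin{equation}\label{inflate}
\Prob\big(K_X\ne\emptyset\ \text{ and }\ d(q_0,K_X)\ge R/2N\big)\le C/R,
\end{equation}
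where $C$ depends only on $m$. Let $\mc L_\nu$ be a maximal $1/2N$-separated subset of $\PP^m$. For $s\ge1$, a ball of radius $s/N$ contains $O(s^{2m})$ of its points.

Let $p\in K_X$ realize the distance $\varrho=d(q_0,K_X)\geq R/2N$, and let $q'$ be the midpoint of a shortest geodesic from $q_0$ to $p$. The function $\Phi=\cos^2d(q',\cdot)$ is smooth on $\PP^m$, with second derivatives bounded independently of $q'$. Its gradient at $p$ has norm $\sin\varrho\ge2\varrho/\pi$. Moreover $\Phi\le\Phi(p)$ on $K_X$, because the ball of center $q'$ and radius $\varrho/2$ is contained in the ball of center $q_0$ and radius $\varrho$.

Choose $q\in\mc L_\nu$ with $d(p,q)\le1/2N$. In a chart centered at $q$ we have $p\in B_1$, and Taylor's formula for $\Phi$ gives (\ref{contact}) with $s=cN\varrho$, where $c>0$ depends only on $m$. Since $R/4\le Nd(q,q_0)\le2N\varrho$, Proposition~\ref{nocontact} bounds the probability in (\ref{inflate}) by
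\[
C\sum_{q\in\mc L_\nu,\ Nd(q,q_0)\ge R/4}\big(Nd(q,q_0)\big)^{-2m-1}\le C'/R .
\]

\textit{Step 2. Finding a ball.} Fix distinct points $q_1,\dots,q_\ell\in\PP^m$, charts centered at these points, and a large integer $R$. Since $\mc A_R$ is open, (G3) and Proposition~\ref{positive} give
\[
\liminf_{\nu\to\infty}\ \Prob\big(\text{the pair of one of these charts belongs to }\mc A_R\big)\ge1-(1-p_0)^\ell .
\]
If the pair of the chart centered at $q_i$ belongs to $\mc A_R$, then $K_X$ misses the ball $\{|w|\le R\}$ of this chart. For large $\nu$ the radius $\arctan(R/N)$ of this ball is at least $R/2N$. Applying (\ref{inflate}) to each $q_i$ we obtain
\[
\liminf_{\nu\to\infty}\ \Prob(K_X=\emptyset)\ge1-(1-p_0)^\ell-C\ell/R .
\]
We let $R\to\infty$ and then $\ell\to\infty$. This proves Theorem~\ref{prob}, and with it Theorems~\ref{A} and~\ref{B}.
\end{proof}

\end{document}
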